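\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\id{\operatorname{id}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\GL{\operatorname{GL}}
\newcommand\HS{\operatorname{HS}}
\newcommand\KL{\operatorname{D}}

\begin{document}
\title{Approximate groups with almost polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $K$-approximate subgroup of an arbitrary group is commensurable with a set which grows polynomially, with degree $O(\log K)$, up to a prescribed radius. This degree is optimal up to the constant.

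We deduce that Marton's polynomial Fre\u{\i}man-Ruzsa conjecture holds in every group of bounded exponent, abelian or not, up to a factor $(\log\log K)^2$ in the exponent. We also show that a $K$-approximate subgroup of a locally indicable group, for instance a torsion-free nilpotent group of any step, lies in $K^{O(\log\log K)}$ cosets of a nilpotent group of Hirsch length $O(\log K)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textsc{The quantitative problem.} A finite set which is nearly closed under multiplication should be close to an algebraic object. A central question of additive combinatorics is whether ``close'' can be taken to depend polynomially on ``nearly''. This paper addresses that question in noncommutative groups. We use two notions due to Tao (see \cite{tao,bg}).

\begin{definition}[Approximate groups]
A finite subset $A$ of a group is a \emph{$K$-approximate group} if $\id\in A=A^{-1}$ and $A^2$ is covered by at most $K$ left translates of $A$. In particular $|A^m|\leq K^{m-1}|A|$ for all $m \geq 1$.
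\end{definition}

\begin{definition}[Control]
A set $A$ is \emph{$K'$-controlled} by a set $B$ if $|B|\leq K'|A|$ and $A\subseteq XB\cap BX$ for some set $X$ with $|X|\leq K'$.
\end{definition}

Logarithms are natural, and we always assume that $K\geq 16$, so that $\log\log K>1$. The letter $C$ stands for an effective absolute constant, which may change from line to line.

For abelian groups the answer is now almost known. We say that a group has \emph{exponent $r$} if $x^r=\id$ for all its elements. Gowers, Green, Manners and Tao \cite{ggmt1,ggmt2} proved the following conjecture of Marton.

\begin{theorem}[Gowers-Green-Manners-Tao]\label{marton}
A $K$-approximate subgroup of an abelian group of exponent $r$ is $K^{Cr^3}$-controlled by a finite subgroup.
\end{theorem}

In a general abelian group, Raghavan \cite{raghavan} has shown that a $K$-approximate group is $K^{C\log\log K}$-controlled by a convex coset progression of dimension at most $C\log K\log\log K$.

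The noncommutative picture is much less precise. Breuillard and Green \cite{bg} showed that in a torsion-free nilpotent group of step $s$ one has $\exp(K^{O_s(1)})$-control by a nilpotent progression. Tointon allowed torsion \cite{tointon1}, and later improved the torsion-free bound to $\exp(O_s(\log^{O(s^2)}K))$ \cite{tointon2}. These arguments reduce the problem to the abelian case, and the bounds deteriorate with $s$. A statement which is uniform in the step was found by Breuillard, Green and Tao \cite{bgt-dim}: in a torsion-free nilpotent group, $A$ lies in $\exp(K^C)$ cosets of a subgroup of Hirsch length at most $K^C$. Hrushovski \cite{hrushovski} proved that an approximate subgroup of any group of bounded exponent is controlled by a finite subgroup, and Breuillard, Green and Tao \cite{bgt} described approximate subgroups of arbitrary groups. Neither proof gives a bound on the number of translates.

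A basic tool in this theory is a lemma of Sanders \cite{sanders1} and Croot and Sisask \cite{cs}. It provides a large set $S$ whose $n$th power is still small, and indeed lies in $A^4$. Even with the refinements of \cite{sanders2}, the method gives only $|S|\geq \exp(-Cn^2\log^2K)|A|$. This loss is exponential in $n$, so it gives no guarantee that the powers of $S$ grow slowly. Our main theorem makes the loss polynomial in $n$, if one asks only that $S^n$ have small cardinality.

\begin{theorem}[Polynomial growth]\label{main}
Let $A$ be a finite nonempty subset of an arbitrary group with $|A^2|\leq K|A|$, and let $n\geq\log K$ be an integer. Then there is a symmetric set $S\subseteq AA^{-1}$, containing the identity, such that
\[
|S|\geq n^{-C\log K}|A|\qquad\text{and}\qquad |S^n|\leq n^{C\log K}|A|.
\]
\end{theorem}

Here is an example showing that the degree $\log K$ is correct. Let $A$ be a very large cube in $\mathbb{Z}^d$, so that $K=2^d$. A set $S$ as in the theorem cannot lie in a hyperplane, and then $|S^n|\geq \lfloor n/2d\rfloor^d|S|$ by the proof of Lemma \ref{hirsch} below.

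For abelian groups, an entropic form of Theorem \ref{main}, with $n$ a fixed power of $\log K$, is the key step of \cite{raghavan}. Like Theorem \ref{marton} it rests on a fibring identity, which uses the fact that $(x,y)\mapsto x+y$ is a homomorphism. We have to find a replacement for that identity.

We deduce two structure theorems. The first extends Theorem \ref{marton}, with a slight loss, to all groups of bounded exponent. The ambient group need not be solvable or even locally finite.

\begin{theorem}[Bounded exponent]\label{exp-thm}
Let $r\geq2$, and let $A$ be a $K$-approximate subgroup of any group of exponent $r$. Then $A$ is $K^{Cr\log^2(r\log K)}$-controlled by a finite subgroup.
\end{theorem}

The second concerns torsion-free groups. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\mathbb{Z}$. Examples include the torsion-free nilpotent groups of every step, all bi-orderable groups, and all torsion-free one-relator groups.

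\begin{theorem}[Locally indicable groups]\label{li-thm}
Let $A$ be a $K$-approximate subgroup of a locally indicable group. Then $A$ is covered by $K^{C\log\log K}$ left cosets of a torsion-free nilpotent subgroup whose Hirsch length, and hence step, is at most $C\log K$.
\end{theorem}

We do not know whether the $\log\log K$ factors can be removed from these two theorems. Nor do we obtain a structure theorem of this quality for all groups. That would require a description of the sets $S$ in Theorem \ref{main} with no hypothesis on the ambient group.

\section{Strategy of the proof}

The proof of Theorem \ref{main} is information-theoretic. We seek a random element $X$ of large entropy, multiplication by which barely changes the distribution of another random element $Y$. Let $\Phi(\lambda)$ be the least entropy that must be given up when such change is penalised at rate $\lambda$. We shall show that $\Phi$ is almost concave as a function of $\log\lambda$. Each doubling of $\lambda$ then costs at most a constant times the first, which costs $O(\log K)$.

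Concavity comes from comparing two operations: multiplying two copies of $X$, and conditioning on their product. The idea of playing these off against one another is taken from \cite{ggmt1}. In our setting the first operation destroys the independence of $X$ and $Y$. We restore it by passing to a path of maximal entropy with prescribed marginals, a variant of the Schr\"odinger bridge (see \cite{leonard}). This occupies \S\S\ref{prelim}--\ref{sets}.

The other two theorems then reduce to the following statements about a single ball in a Cayley graph. In both, $S$ is a finite symmetric set containing the identity, and $M$ and $n$ are integers such that
\begin{equation}\label{growth}
|S^n|\leq e^M|S|.
\end{equation}
It is essential that nothing depends on $|S|$.

\begin{proposition}[Slow growth in bounded exponent]\label{exp-prop}
Suppose that $S$ lies in a group of exponent $r \geq 2$, and that \eqref{growth} holds with $M\geq\max(r,C)$ and $n\geq M^{Cr\log M}$. Then $|\langle S\rangle|\leq 2e^M|S|$.
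\end{proposition}

\begin{proposition}[Slow growth in locally indicable groups]\label{li-prop}
Suppose that $S$ lies in a locally indicable group, and that \eqref{growth} holds with $M\geq C$ and $n\geq M^C$. Then $\langle S\rangle$ has a nilpotent subgroup of Hirsch length $h\leq M/\log M$ and index at most $(2h)!$.
\end{proposition}

These are proved in \S\ref{exp-sec} and \S\ref{li-sec} respectively. The first needs a counting lemma for matrices, which we defer to Appendix \ref{app}.

\begin{proof}[Deduction of Theorems \ref{exp-thm} and \ref{li-thm}]
Write $L=\log K$, and let $C'$ be a sufficiently large absolute constant. For Theorem \ref{exp-thm} take $M=\lceil C'rL\log^2(rL)\rceil$ and $n=\lceil M^{Cr\log M}\rceil$. For Theorem \ref{li-thm} take $M=\lceil C'L\log L\rceil$ and $n=\lceil M^C\rceil$. In both cases $L\log n/M$ can be made arbitrarily small by the choice of $C'$. Theorem \ref{main} therefore gives $S\subseteq A^2$ satisfying \eqref{growth} and $|S|\geq e^{-M}|A|$.

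If $A$ meets $m$ left cosets of $\langle S\rangle$ then $m|S|\leq|A^3|$, and so $m\leq K^2e^M$. By symmetry the same holds for right cosets. In the first case Proposition \ref{exp-prop} gives $|\langle S\rangle|\leq 2Ke^M|A|$. In the second, Proposition \ref{li-prop} gives a nilpotent subgroup of $\langle S\rangle$ of Hirsch length $O(L)$ and index $e^{O(L\log L)}$. It is torsion-free, as every locally indicable group is.
\end{proof}

\section{Preliminaries from information theory}\label{prelim}

All random variables take finitely many values. We write $\HH$ for Shannon entropy, $\II$ for mutual information and $\KL(p\|q)$ for relative entropy. We use the chain rule and the data processing inequality freely. Recall that $\II(X;Y)$ is the average over $X$ of the relative entropy of the conditional law of $Y$ with respect to its unconditional law. We also need the standard inequalities
\begin{equation}\label{pinsker}
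\|p-q\|_1^2\leq 2\KL(p\|q),\qquad \|\sqrt p-\sqrt q\|_2^2\leq \KL(p\|q).
\end{equation}
If $p$ is the law of a random group element $Y$, then $gp$ denotes the law of $gY$.

From here to the end of \S\ref{sets}, $A$ is as in Theorem \ref{main}, and $U$ is uniform on $A$ and independent of everything else. We measure how far a random element $Y$ is from $A$ by
\[
a(Y):=\HH(YU)-\log|A|.
\]
Since $\HH(YU)\geq\max(\HH(Y),\HH(U))$, we have $a(Y)\geq0$ and $\HH(Y)\leq\log|A|+a(Y)$.

\begin{lemma}\label{basic}
For any jointly distributed random group elements $X$ and $Y$,
\begin{enumerate}
\item $a(XY)\leq a(Y)+\II(X;XY)$;
\item $\HH(X)\leq\log|A|+a(Y)+\II(X;XY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\HH(XYU)=\HH(YU|X)+\II(X;XYU)\leq\HH(YU)+\II(X;XY)$, which is (1). For (2), note that $\HH(X|XY)=\HH(Y|XY)\leq\HH(Y)$.
\end{proof}

\section{An almost concave function}\label{concave-sec}

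\begin{definition}[Cost and width]
A \emph{pair} $(X,Y)$ consists of two jointly distributed random group elements. Its \emph{cost} is
\[
\Delta(X,Y):=\log|A|-\HH(X)+2a(Y),
\]
and its \emph{width} is
\[
w(X,Y):=\begin{cases}\II(X;XY)&\text{if $X$ and $Y$ are independent,}\\ 2\,\II(X;Y)+2\,\II(X;XY)&\text{otherwise.}\end{cases}
\]
For $\lambda\geq1$, let $\Phi(\lambda)$ be the infimum of $\Delta+\lambda w$ over all pairs.
\end{definition}

The factor $2$ is dictated by the example in which $Y$ is a standard Gaussian and $X$ is a Gaussian of small variance $\varepsilon$. The width is then about $\varepsilon/2$ both when $X$ is independent of $Y$ and when they are coupled, jointly Gaussian, so that $X+Y$ has the law of $Y$.

For every pair we have
\begin{equation}\label{width}
\II(X;Y)+\II(X;XY)\leq w\leq2\,\II(X;Y)+2\,\II(X;XY),
\end{equation}
and Lemma \ref{basic} (2) gives
\begin{equation}\label{cost}
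\Delta\geq a(Y)-w.
\end{equation}
Thus $\Phi$ is nonnegative and nondecreasing. Taking $X$ and $Y$ independent and uniform on $A$ shows that
\begin{equation}\label{start}
\Phi(2)\leq4\log K.
\end{equation}
The next proposition is the heart of the paper.

\begin{proposition}\label{split}
For every pair $(X,Y)$, of cost $\Delta$ and width $w$, and every $\lambda\geq2$,
\[
\Phi(\lambda/2)+\Phi(2\lambda)\leq2(\Delta+\lambda w)+7\sqrt\lambda\,w.
\]
\end{proposition}

\begin{proof}
We shall construct a \emph{product pair}, of cost $\Delta_+$ and width $w_+$, and a random \emph{fibre pair}, of expected cost $\Delta_-$ and expected width $w_-$. We then use
\begin{equation}\label{compete}
\Phi(\lambda/2)+\Phi(2\lambda)\leq\Delta_++\Delta_-+\tfrac12\lambda w_++2\lambda w_-.
\end{equation}

\emph{Case 1: $X$ and $Y$ are independent.} Let $X'$ be a copy of $X$ independent of $(X,Y)$. Put $Z=XX'^{-1}$ and $\beta=\II(Z;XY)$.

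The product pair is $(Z,X'Y)$, whose product is $XY$. Interchanging $X$ and $X'$ inverts $Z$, so $\II(Z;X'Y)=\beta$ as well. Hence $w_+\leq4\beta$.

The fibre pair is $(X,Y)$ conditioned on the value of $Z$. Its two entries are still independent, so
\[
w_-=\II(X;XY|Z)=\II(X,X';XY)-\II(Z;XY)=w-\beta.
\]
Thus $\frac12\lambda w_++2\lambda w_-\leq2\lambda w$. Also $\HH(Z)+\HH(X|Z)=2\HH(X)$, and $a(X'Y)\leq a(Y)+w$ by Lemma \ref{basic} (1). So $\Delta_++\Delta_-\leq2\Delta+2w$, and \eqref{compete} gives the result.

\emph{Case 2: $X$ and $Y$ are not independent.} Choose an even integer $m$ with $\sqrt\lambda+1\leq m\leq\sqrt\lambda+3$. Consider random sequences $(Y_0,\dots,Y_m)$, with steps $X_j:=Y_jY_{j-1}^{-1}$, subject to two conditions:
\begin{itemize}
\item $Y_0$ and $Y_m$ each have the law of $Y$;
\item $X_j$ has the law of $X$ for odd $j$, and that of $X^{-1}$ for even $j$.
\end{itemize}
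One example is the Markov chain in which $(Y_{j-1},Y_j)$ has the law of $(Y,XY)$ for odd $j$ and of $(XY,Y)$ for even $j$. Its entropy is
\begin{equation}\label{zigzag}
\HH(Y)+\tfrac m2\big(\HH(X|Y)+\HH(X|XY)\big)=\HH(Y)+m\HH(X)-mw/4.
\end{equation}
The admissible laws form a compact set of measures on a fixed finite set. Fix one which maximises $\HH(Y_0,\dots,Y_m)$. It has two properties.

First, it is a Markov chain. Indeed the Markov chain with the same laws for all the $(Y_{j-1},Y_j)$ is admissible, and it would otherwise have strictly larger entropy.

Second, let $1\leq j\leq m-1$ and put $Z_j:=X_{j+1}X_j=Y_{j+1}Y_{j-1}^{-1}$. Then
\begin{equation}\label{ci}
X_j\text{ and }Y_{j-1}\text{ are independent given }Z_j.
\end{equation}
To see this, let $\mathcal Y=(Y_i)_{i\neq j}$, which determines $Z_j$. The entropy of the sequence is $\HH(\mathcal Y)+\HH(X_j|\mathcal Y)$. Keep $\mathcal Y$, and resample $X_j$, and with it $Y_j$, from the law of $X_j$ given $Z_j$. This preserves the law of $(X_j,Z_j)$, and hence that of $X_{j+1}$, so the new sequence is admissible. Its entropy is $\HH(\mathcal Y)+\HH(X_j|Z_j)$. Maximality forces $\HH(X_j|\mathcal Y)=\HH(X_j|Z_j)$, which implies \eqref{ci}.

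Write $f_j=\II(X_j;Y_{j-1})$ and $g_j=\II(X_j;Y_j)$. Computed forwards, the entropy of the chain is $\HH(Y)+m\HH(X)-\sum f_j$. Computed backwards, it is $\HH(Y)+m\HH(X)-\sum g_j$. Comparison with \eqref{zigzag} gives
\begin{equation}\label{fg}
\sum_{j=1}^mf_j=\sum_{j=1}^mg_j\leq mw/4.
\end{equation}
In particular $a(Y_j)\leq a(Y)+mw/4$ for all $j$, by Lemma \ref{basic} (1).

Fix $1\leq j\leq m-1$. By the Markov property, the entropies of $(X_j,X_{j+1})$ conditional on $Y_{j-1}$, on $Y_j$ and on $Y_{j+1}$ are respectively
\[
2\HH(X)-f_j-f_{j+1},\qquad2\HH(X)-g_j-f_{j+1},\qquad2\HH(X)-g_j-g_{j+1}.
\]
Its unconditional entropy is at most $2\HH(X)$. Take the product pair to be $(Z_j,Y_{j-1})$, whose product is $Y_{j+1}$. The first and third formulae give
\[
w_+\leq2(f_j+f_{j+1}+g_j+g_{j+1}).
\]
Take the fibre pair to be $(X_j,Y_{j-1})$ conditioned on the value of $Z_j$. By \eqref{ci} and the second formula,
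\[
w_-=\II(X_j;Y_j|Z_j)\leq\II(X_j,X_{j+1};Y_j)\leq g_j+f_{j+1}.
\]
For the costs, we have $\HH(Y_{j-1}U|Z_j)\leq\HH(Y_{j-1}U)$ and
\[
\HH(Z_j)+\HH(X_j|Z_j)=\HH(X_j,X_{j+1})\geq2\HH(X)-g_j-f_{j+1}\geq2\HH(X)-mw/2.
\]
Therefore $\Delta_++\Delta_-\leq2\Delta+mw/2+4\cdot mw/4$.

Now average \eqref{compete} over $j$. By \eqref{fg}, the averages of $w_+$ and $w_-$ are at most $2w\cdot\frac m{m-1}$ and $\frac w2\cdot\frac m{m-1}$. We obtain
\[
\Phi(\lambda/2)+\Phi(2\lambda)\leq2\Delta+2\lambda w+\Big(\frac{3m}2+\frac{2\lambda}{m-1}\Big)w,
\]
and the bracket is at most $7\sqrt\lambda$.
\end{proof}

\begin{corollary}\label{phi}
If $\lambda\geq2$ is a power of two then $\Phi(\lambda)\leq C\log K\log\lambda$.
\end{corollary}

\begin{proof}
Put $\delta(\lambda)=\Phi(\lambda)-\Phi(\lambda/2)$, and take a pair with $\Delta+\lambda w\leq\Phi(\lambda)+\varepsilon$. Since $\Delta+\lambda w/2\geq\Phi(\lambda/2)$, we have $\lambda w\leq2\delta(\lambda)+2\varepsilon$. Apply Proposition \ref{split} and let $\varepsilon\to0$, to get
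\[
\delta(2\lambda)\leq(1+14\lambda^{-1/2})\,\delta(\lambda).
\]
The product of these factors over all powers of two converges. Hence $\delta(\lambda)\leq C\delta(2)$, and the result follows from \eqref{start}.
\end{proof}

\section{From pairs to sets of polynomial growth}\label{sets}

In this section we prove Theorem \ref{main}. Let $\lambda$ be a power of two between $n^{C'}$ and $2n^{C'}$, where $C'$ is a large absolute constant. By Corollary \ref{phi} there is a pair $(X,Y)$ with $\Delta+\lambda w\leq R$, where $R=C\log K\log\lambda\geq1$. Using \eqref{cost}, we find that
\begin{equation}\label{pair}
\HH(X)\geq\log|A|-R\qquad\text{and}\qquad a(Y)+(\lambda-1)w\leq R.
\end{equation}
As $n\geq\log K$, we may choose $C'$ so that $16n\sqrt w\leq1$.

Let $p$ and $q$ be the laws of $Y$ and $XY$, and let $p_x$ be the law of $Y$ given $X=x$. By \eqref{pinsker} and \eqref{width},
\[
\E\|Xp-q\|_1\leq\E\|p-p_X\|_1+\E\|Xp_X-q\|_1\leq\sqrt{2\II(X;Y)}+\sqrt{2\II(X;XY)}\leq2\sqrt w.
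\]
So the set $T=\{x:\|xp-q\|_1\leq4\sqrt w\}$ satisfies $\PP(X\in T)\geq1/2$.

We next find a large part of $T$ inside a translate of $A^{-1}$. Put $V=XYU$. By \eqref{pair} and Lemma \ref{basic} (1),
\begin{align*}
\HH(X|Y,V)&=\HH(X|Y)+\log|A|-\HH(V|Y)\\
&\geq\HH(X)-\II(X;Y)-a(XY)\geq\log|A|-2R.
\end{align*}
Conditioning further on whether $X\in T$ lowers this by at most $\log2\leq R$. Given $Y=y$ and $V=v$, the element $X$ lies in $vA^{-1}y^{-1}$, so each of the entropies being averaged is at most $\log|A|$. Since $\PP(X\in T)\geq1/2$, there are $y$ and $v$ for which
\[
T_0:=T\cap vA^{-1}y^{-1}\quad\text{has}\quad|T_0|\geq e^{-6R}|A|.
\]
Set $S=y^{-1}T_0^{-1}T_0\,y$. This is a symmetric subset of $AA^{-1}$ which contains the identity, and $|S|\geq e^{-6R}|A|$.

It remains to bound $|S^n|$. Let $\nu$ be the law of $y^{-1}YU$. For $x,x'\in T$ we have $\|x^{-1}x'p-p\|_1\leq8\sqrt w$, so $\|s\nu-\nu\|_1\leq8\sqrt w$ for $s\in S$. Consequently
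\[
\|g\nu-\nu\|_1\leq1/2\qquad\text{for all }g\in S^n.
\]
Now $\nu\leq1/|A|$ pointwise, and $\nu$ has entropy at most $\log|A|+R$. By Markov's inequality the set $E=\{x:\nu(x)\geq e^{-4R}/|A|\}$ has $\nu(E)\geq3/4$. Hence $(g\nu)(E)\geq1/2$ for all $g\in S^n$. The sum of $(g\nu)(E)$ over the whole group is $|E|$, and so
\[
|S^n|\leq2|E|\leq2e^{4R}|A|.
\]
Since $R=O(\log K\log n)$, Theorem \ref{main} follows.\qed

\section{Groups of bounded exponent}\label{exp-sec}

We now prove Proposition \ref{exp-prop}. Put $G=\langle S\rangle$ and
\[
\Lambda=M^{2000r},\qquad N=\Lambda^3M^4.
\]
Decreasing $n$ preserves \eqref{growth}, so we may take $n=\lceil N^{30\log M}\rceil$. We shall often use that $M\geq r$ and that $M$ exceeds a large absolute constant. In particular $\log n\leq M^2$.

If $G$ is too large, we shall find an almost harmonic cocycle. Following Ozawa's proof of Gromov's theorem \cite{ozawa}, which builds on Erschler and Karlsson \cite{ek}, we show that slow growth forces a definite part of its variance to lie in one direction. The exponent will force the opposite.

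\textsc{The random walk.} By \eqref{growth} there is $1 \leq l\leq5M$ with $|S^{l+1}|\leq\frac54|S^l|$. Let $\nu$ be uniform on $S^l$ and put $\mu=\nu*\nu$. Then $\supp\mu=S^{2l}$, and $\|s\mu-\mu\|_1\leq1/2$ for $s\in S$. Let $s_1,s_2,\dots$ be independent with law $\mu$, and write $W_t=s_1\cdots s_t$.

If $\pi$ is an orthogonal representation of $G$ on a real Hilbert space, then $\pi(\mu)=\pi(\nu)^2$ is a positive self-adjoint contraction. A \emph{cocycle} for $\pi$ is a map $b$ satisfying $b(gh)=b(g)+\pi(g)b(h)$. We write $\|b\|_\mu=(\E|b(s_1)|^2)^{1/2}$ and $\bar b=\E b(s_1)$. We have
\begin{equation}\label{mart}
b(W_\tau)=\sum_{i=1}^\tau\pi(W_{i-1})\big(b(s_i)-\bar b\big)+\sum_{i=1}^\tau\pi(W_{i-1})\bar b,
\end{equation}
where the first sum is a martingale and the second has norm at most $\tau|\bar b|$.

\begin{lemma}\label{tails}
Let $b$ be a cocycle with $\|b\|_\mu\leq\sigma$, and let $g\in\supp\mu$. Then $|b(g)|\leq40M\sigma$. If moreover $|\bar b|\leq\sigma/\sqrt\tau$ for some integer $\tau\geq1$, then
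\[
\PP\big(|b(gW_\tau)|>M^4\sigma\sqrt\tau\big)\leq\tfrac12n^{-10}.
\]
\end{lemma}

\begin{proof}
The set $E=\{x:|b(x)|\leq2\sigma\}$ has $\mu(E)\geq3/4$, so $\mu(s^{-1}E)\geq1/2$ for $s\in S$. Thus $S\subseteq EE^{-1}$, and $|b|\leq4\sigma$ on $S$. This gives the first claim.

The increments of the martingale in \eqref{mart} therefore have norm at most $c=80M\sigma$. Azuma's inequality in Hilbert space \cite[Theorem 3.5]{pinelis} states that the norm of such a martingale exceeds $uc\sqrt\tau$ with probability at most $2e^{-u^2/2}$. Take $u=M^2$.
\end{proof}

From now on we suppose, for a contradiction, that $|G|>2e^M|S|$ (possibly $G$ is infinite). Let $\pi$ be the left regular representation on real $\ell^2(G)$.

\begin{lemma}\label{harmonic}
There is a cocycle $b$ for $\pi$ with $\|b\|_\mu=1$ and $|\bar b|\leq n^{-1/4}$.
\end{lemma}

\begin{proof}
Suppose that the spectral subspace of $1-\pi(\mu)$ for the interval $(0,n^{-1/2}]$ is zero. The vectors fixed by $\pi(\mu)$ are constant, and $\|\mu\|_2^2\leq1/|S|$. With $t=\lfloor n/10M\rfloor$ the measure $\mu^{*t}$ is supported on $S^n$, so
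\[
\frac{e^{-M}}{|S|}\leq\|\mu^{*t}\|_2^2\leq\frac1{|G|}+\frac{(1-n^{-1/2})^{2(t-1)}}{|S|}\leq\frac1{|G|}+\frac{e^{-M}}{2|S|}.
\]
This contradicts our assumption. So the subspace contains a vector $f$ with $2\langle(1-\pi(\mu))f,f\rangle=1$. Put $b(g)=\pi(g)f-f$. Then $\|b\|_\mu=1$ and $|\bar b|^2=|(1-\pi(\mu))f|^2\leq n^{-1/2}$.
\end{proof}

Fix this cocycle. For an operator $Q$ write $Q^g=\pi(g)Q\pi(g)^{-1}$ and $\mathcal TQ=\E Q^{s_1}$. On Hilbert-Schmidt operators $\mathcal T$ is a positive self-adjoint contraction. Define
\[
Q_0=\E\,b(s_1)\otimes b(s_1),\qquad v(t)=\|\mathcal T^tQ_0\|,
\]
where $\|\cdot\|$ is the operator norm. The function $v$ is nonincreasing, and $v(0)\leq\tr Q_0=1$.

\textsc{Variance and information.} Fix a time $1\leq\tau\leq n^{1/10}$. For $u:G\to\mathbb R$ and $g\in\supp\mu$, write
\[
\partial_gu=\E u(gW_\tau)-\E u(W_{\tau+1}),\qquad[u]=\max_{g\in\supp\mu}\big(\E u(gW_\tau)^2\big)^{1/2}.
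\]
For any map $\chi$ defined on $G$, put $I_\tau(\chi)=\II(s_1;\chi(W_{\tau+1}))$.

\begin{lemma}\label{compare}
For each $g\in\supp\mu$, let $u_g$ be a function which factors through $\chi$ and has $[u_g]\leq B$. Then
\[
\Big(\sum_g\mu(g)|\partial_gu_g|^2\Big)^{1/2}\leq2B\sqrt{I_\tau(\chi)}.
\]
Moreover $I_\tau(\chi)\leq M/\tau$ for every $\chi$.
\end{lemma}

\begin{proof}
Let $p_g$ and $p$ be the laws of $\chi(gW_\tau)$ and $\chi(W_{\tau+1})$, so that $p=\sum_g\mu(g)p_g$. Write $p_g-p=(\sqrt{p_g}-\sqrt p)(\sqrt{p_g}+\sqrt p)$. The Cauchy-Schwarz inequality and \eqref{pinsker} give $|\partial_gu_g|^2\leq4B^2\KL(p_g\|p)$. Averaging over $g$ proves the first claim.

Next, $I_\tau(\chi)\leq\II(s_1;W_{\tau+1})=\HH(W_{\tau+1})-\HH(W_\tau)$. By data processing this last quantity is nonincreasing in $\tau$. It is therefore at most $(\HH(W_{\tau+1})-\HH(W_1))/\tau$, which is at most $M/\tau$ by \eqref{growth}.
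\end{proof}

We apply this to the functions $u(x)=\langle b(x),\xi\rangle$ with $|\xi|\leq1$. Suppose that $t\geq1$ and $M^4t\leq\tau\leq n^{1/10}$. In any direction, the martingale in \eqref{mart} has variance at most $\sum_{i<\tau}v(i)\leq t+\tau v(t)$. Using Lemmas \ref{tails} and \ref{harmonic}, we get
\begin{equation}\label{variance}
[u]\leq\sqrt{t+\tau v(t)}+1+40M\leq\sqrt\tau\big(\sqrt{v(t)}+42/M\big)
\end{equation}
and
\begin{equation}\label{mean}
|\partial_gu-\langle b(g),\xi\rangle|\leq(2\tau+1)|\bar b|\leq M^{-2}.
\end{equation}

\begin{lemma}\label{lower}
If $1\leq t\leq M^{-4}n^{1/10}$ then $v(t)\geq1/5M$.
\end{lemma}

\begin{proof}
Take $\tau=M^4t$ and $u_g=\langle b(\cdot),\xi_g\rangle$, where $\xi_g$ is a unit vector with $\langle b(g),\xi_g\rangle=|b(g)|$. Apply Lemma \ref{compare} with $\chi$ the identity map. By \eqref{variance} and \eqref{mean} we get $1\leq2\sqrt M(\sqrt{v(t)}+42/M)+M^{-2}$, and the claim follows.
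\end{proof}

\textsc{Using the exponent.} The next lemma completes the proof of Proposition \ref{exp-prop}. Indeed, with $k=\lfloor2\log M\rfloor$ it gives $v(N^k)\leq2^{-k}<1/5M$, contrary to Lemma \ref{lower}.

\begin{lemma}\label{decay}
If $1\leq t\leq N^{-1}n^{1/10}$ then $v(Nt)\leq\frac12v(t)$.
\end{lemma}

\begin{proof}
Write $\alpha=v(t)$, so that $\alpha\geq1/5M$. Put $\tau_0=M^4t$, $\tau_1=\Lambda\tau_0$ and $T=\Lambda^2\tau_1=Nt$.

\emph{Step 1: almost invariant subspaces.} Let $\xi$ be a unit vector, and put $R=\mathcal T^T(\xi\otimes\xi)$. This is a positive operator of finite rank and trace $1$. Let $P_\theta$ be its spectral projection for $(\theta,1]$, and let $D_\theta$ be the rank of $P_\theta$. Then
\[
\langle(\mathcal T^TQ_0)\xi,\xi\rangle=\tr(RQ_0)=\int_0^1\|P_\theta b\|_\mu^2\,d\theta,\qquad\int_0^1D_\theta\,d\theta=1.
\]
Discard those $\theta$ which are at most $M^{-2}$ or within $M^{-5}$ of an eigenvalue of $R$. At most $2M^2$ eigenvalues exceed $M^{-2}/2$, so the discarded set has measure at most $2M^{-2}\leq\alpha/4$. Fix one of the remaining $\theta$, and write $P=P_\theta$ and $D=D_\theta$, so that $D\leq M^2$. It suffices to prove that
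\begin{equation}\label{goal}
\|Pb\|_\mu^2\leq D\alpha/4,
\end{equation}
and we may assume that $D\geq1$.

The map $c(g)=R^g-R$ is a cocycle with values in the Hilbert-Schmidt operators. By the spectral theorem for $\mathcal T$,
\[
\|c\|_\mu^2=2\langle(1-\mathcal T)R,R\rangle\leq1/T,\qquad\|\bar c\|_{\HS}=\|(1-\mathcal T)R\|_{\HS}\leq1/T.
\]
Define
\[
\Omega=\{g\in G:\ |b(g)|\leq M^4\sqrt{\tau_1},\ \|c(g)\|_{\HS}\leq M^4/\Lambda\}.
\]
Lemma \ref{tails}, applied to $b$ and to $c$, shows that
\begin{equation}\label{omega}
\PP(gW_\tau\notin\Omega)\leq n^{-10}\qquad(g\in\supp\mu,\ 1\leq\tau\leq\tau_1).
\end{equation}
We have $P=\phi(R)$ for a function $\phi$ with Lipschitz constant at most $M^5$. Expanding in eigenbases of $R$ and $R^g$ gives $\|\phi(R^g)-\phi(R)\|_{\HS}\leq M^5\|R^g-R\|_{\HS}$. Hence
\begin{equation}\label{invariant}
\|P^g-P\|\leq\varepsilon:=M^9/\Lambda\qquad(g\in\Omega).
\end{equation}

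\emph{Step 2: there are few rotations.} Let $V$ be the range of $P$. For $g\in\Omega$, let $\rho(g)$ be the orthogonal part in the polar decomposition of $P\pi(g)|_V$. By \eqref{invariant}, $|\pi(g)^{\pm1}z-\rho(g)^{\pm1}z|\leq2\varepsilon|z|$ for $z\in V$. For $g,h\in\Omega$ we have $(g^{-1}h)^r=\id$, and therefore
\[
\|(\rho(g)^{-1}\rho(h))^r-1\|\leq\eta:=4r\varepsilon.
\]
Note that $\eta\leq(2D)^{-8r}$. Every eigenvalue of $\rho(g)^{-1}\rho(h)$ is within $\eta$ of an $r$th root of unity, so $\|\rho(g)-\rho(h)\|$ is either at most $\eta$ or at least $3/r$. Correspondingly $\|(\pi(g)-\pi(h))P\|$ is either at most $2\eta$ or at least $2/r$. Write $g\sim h$ in the former case. This is an equivalence relation on $\Omega$, and by Lemma \ref{matrices} it has at most $2(D^2+1)^{4rD}$ classes.

Let $\chi(g)$ be the class of $g$ if $g\in\Omega$, and a new symbol otherwise. The logarithm of the number of values of $\chi$ is at most $17rD\log M$.

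If $x,x',gx,gx'$ all lie in $\Omega$, then $gx\sim gx'$ exactly when $x\sim x'$. So by \eqref{omega}, outside an event of probability $2n^{-10}$, the pair $(s_1,\chi(W_{\tau+1}))$ determines $\chi(s_2\cdots s_{\tau+1})$. Fano's inequality gives $\HH(\chi(W_{\tau+1})|s_1)\geq\HH(\chi(W_\tau))-1/n$, that is,
\[
I_\tau(\chi)\leq\HH(\chi(W_{\tau+1}))-\HH(\chi(W_\tau))+1/n.
\]
The sum of the right-hand side over $\tau_0\leq\tau<\tau_1$ is at most $20rD\log M$. The sum of $1/\tau$ over the same range is at least $\log\Lambda=2000r\log M$. We may therefore fix $\tau$ in this range with
\begin{equation}\label{little}
\tau I_\tau(\chi)\leq D/100.
\end{equation}

\emph{Step 3: the rotation determines the position.} Suppose that $g\sim h$, and put $x=g^{-1}h$. For a unit vector $z\in V$ we have $|\pi(x)^{-j}z-z|\leq2j\eta$. Since
\[
0=\langle b(x^r),z\rangle=\sum_{j=0}^{r-1}\langle b(x),\pi(x)^{-j}z\rangle,
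\]
it follows that $|Pb(x)|\leq(r-1)\eta|b(x)|$. Now $b(h)-b(g)=\pi(g)b(x)$, so \eqref{invariant} gives
\begin{equation}\label{position}
|Pb(h)-Pb(g)|\leq r\eta|b(x)|\leq2r\eta M^4\sqrt{\tau_1}\leq8M^{15}\Lambda^{-1/2}\sqrt\tau.
\end{equation}

\emph{Step 4: conclusion.} For $g\in\supp\mu$, choose a unit vector $\xi_g\in V$ with $\langle b(g),\xi_g\rangle=|Pb(g)|$, and put $u_g=\langle b(\cdot),\xi_g\rangle$. Define $u_g'$ to be zero off $\Omega$, and on each class to be the value of $u_g$ at a fixed representative. Let $u_g''=u_g-u_g'$.

On $\Omega$ we bound $u_g''$ by \eqref{position}. Off $\Omega$ we use \eqref{omega}, and the fact that $|b|\leq40M(\tau+1)\leq n$ on the support of $W_{\tau+1}$. This gives $[u_g'']\leq M^{-3}\sqrt\tau$. Then \eqref{variance} and the bound $\alpha\geq1/5M$ give $[u_g']\leq\frac32\sqrt{\tau\alpha}$.

Apply Lemma \ref{compare} to the $u_g'$ with the map $\chi$, and to the $u_g''$ with the identity map. By \eqref{mean} and \eqref{little},
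\[
\|Pb\|_\mu\leq3\sqrt{\tau\alpha I_\tau(\chi)}+2M^{-5/2}+M^{-2}\leq\tfrac3{10}\sqrt{D\alpha}+2M^{-2}\leq\tfrac12\sqrt{D\alpha}.
\]
This is \eqref{goal}.
\end{proof}

\section{Locally indicable groups}\label{li-sec}

Finally we prove Proposition \ref{li-prop}. Again put $G=\langle S\rangle$. We use Milnor's argument \cite{milnor} along a logarithmic number of terms of the derived series, as Eberhard and Maini \cite{em} do for residually solvable groups. It must be adapted so as to measure growth relative to $|S|$. Standard facts about polycyclic groups may be found in \cite{segal}.

Call a set $W$ \emph{separated} if $w^{-1}w'\notin S^2$ for all distinct $w,w'\in W$. The translates $wS$ are then disjoint, so by \eqref{growth}
\begin{equation}\label{packing}
\text{a separated subset of $S^{n-1}$ has at most $e^M$ elements.}
\end{equation}
In our applications all words will have length $M^{O(1)}$, which is less than $n$.

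\begin{lemma}\label{milnor-lem}
Let $m\geq2$ satisfy $2M(m+4M)<n$. If a normal subgroup $H$ of $G$ is the normal closure of $S^m\cap H$, then it is generated by $S^{m+4M}\cap H$.
\end{lemma}

\begin{proof}
Put $H_i=\langle S^{m+2i}\cap H\rangle$. If $H_i=H_{i+1}$ for some $i<2M$, then $H_i$ is normalised by $S$ and so equals $H$. Otherwise choose $g_i\in(S^{m+2i}\cap H)\setminus H_{i-1}$ for $1\leq i\leq2M$. The $4^M$ products $g_{2M}^{e_{2M}}\cdots g_1^{e_1}$ with $e_i\in\{0,1\}$ lie in distinct left cosets of $H_0$ in $H$. As $S^2\cap H\subseteq H_0$, they form a separated set. This contradicts \eqref{packing}.
\end{proof}

A solvable subgroup of $\GL_M(\mathbb Q)$ has derived length $O(\log M)$ \cite{newman}. Fix $j=O(\log M)$ such that this length is always at most $j-2$. Let $G^{(i)}$ be the derived series of $G$. The subgroup $G^{(i+1)}$ is the normal closure of the commutators of any generating set of $G^{(i)}$. So Lemma \ref{milnor-lem} and induction show that
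\begin{equation}\label{short}
G^{(i)}=\langle S^m\cap G^{(i)}\rangle\quad\text{for }0 \leq i\leq j,\qquad\text{where }m=4^{j+1}M=M^{O(1)}.
\end{equation}
In particular $G/G^{(j)}$ is polycyclic.

\begin{lemma}\label{hirsch}
The Hirsch length $h$ of $G/G^{(j)}$ is at most $M/\log M$.
\end{lemma}

\begin{proof}
Otherwise there are surjections $\psi_i:G^{(i)}\to\mathbb Z^{h_i}$, for $0\leq i<j$, with $\sum h_i=\lfloor M/\log M\rfloor+1$. For each $i$, choose $x_1,\dots,x_{h_i}\in S^m\cap G^{(i)}$ to maximise $|\det(\psi_i(x_1),\dots,\psi_i(x_{h_i}))|$. This is nonzero by \eqref{short}. By Cramer's rule, every element of $\psi_i(S^2\cap G^{(i)})$ has coordinates in $[-1,1]$ with respect to the basis $\psi_i(x_k)$. Put
\[
E_i=\{x_1^{2e_1}\cdots x_{h_i}^{2e_{h_i}}:0\leq e_k<M\}.
\]
Consider two products $w=w_0\cdots w_{j-1}$ and $w'=w_0'\cdots w_{j-1}'$, with $w_i,w_i'\in E_i$, which first differ at the index $i$. Then $w^{-1}w'\in G^{(i)}$, and $\psi_i(w^{-1}w')$ has a coordinate of modulus at least $2$. So these products form a separated set of size $M^{\sum h_i}>e^M$, contrary to \eqref{packing}.
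\end{proof}

\begin{lemma}
We have $G^{(j-1)}=\{\id\}$. Thus $G$ is polycyclic of Hirsch length $h$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the quotient of $G/G^{(j)}$ by its largest finite normal subgroup. The Fitting subgroup $F$ of $\Gamma$ is torsion-free nilpotent and contains its own centraliser. So $\Gamma/Z(F)$ acts faithfully on the rational Lie algebra of $F$, which has dimension at most $h\leq M$. Hence $\Gamma$ has derived length at most $j-1$, and $G^{(j-1)}/G^{(j)}$ is finite. By \eqref{short} the group $G^{(j-1)}$ is finitely generated, so local indicability forces it to be trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{li-prop}]
Conjugation makes $\bigoplus_i(G^{(i)}/G^{(i+1)})\otimes\mathbb Q$ into a $G$-module. Let $Q\leq\GL_h(\mathbb Q)$ be the image of $G$ acting on the direct sum of its composition factors. We claim that $Q$ is finite.

Suppose not. The last infinite term of the derived series of $Q$ has infinite abelianisation, so by \eqref{short} some $g\in S^m$ has infinite order in $Q$. A completely reducible solvable linear group is virtually diagonalisable over $\mathbb C$. Hence on some $(G^{(i)}/G^{(i+1)})\otimes\mathbb C$ the element $g$ has an eigenvalue which is not a root of unity. This eigenvalue is a nonzero algebraic integer of degree at most $h$. By a theorem of Blanksby and Montgomery \cite{bm}, such a number has a conjugate of modulus at least $1+(30h^2\log6h)^{-1}$.

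Put $\gamma=g^{M^4}$. We obtain a nonzero homomorphism $\psi:G^{(i)}\to\mathbb C$ and a number $z$ with $|z|\geq3$ such that $\psi(\gamma x\gamma^{-1})=z\psi(x)$ for all $x$. Choose $x\in S^m\cap G^{(i)}$ to maximise $|\psi(x)|$, which is then positive. The $4^M$ products
\[
\prod_{k=1}^{2M}(\gamma^kx\gamma^{-k})^{e_k},\qquad e_k\in\{0,1\},
\]
have images under $\psi$ which are at least $\frac32|\psi(x)|$ apart. They are therefore separated, contrary to \eqref{packing}. This proves the claim.

By Minkowski's theorem, the order of a finite subgroup of $\GL_h(\mathbb Q)$ divides $(2h)!$. So the kernel $G_1$ of $G\to Q$ has index at most $(2h)!$. By construction $G_1$ has a finite series of normal subgroups in which every factor is finite or central. By theorems of Baer and Hall \cite[\S14.5]{robinson}, a group is finite-by-nilpotent if and only if some term of its upper central series has finite index. Central extensions therefore preserve this property, and by induction along the series $G_1$ is finite-by-nilpotent. Being torsion-free, it is nilpotent.
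\end{proof}

\appendix

\section{On matrices of approximately bounded exponent}\label{app}

Burnside showed that a complex linear group of finite exponent is finite. We need a version which tolerates errors of polynomial size in the dimension $D$. A volume argument would give a bound exponential in $D^2$, which is too weak for \eqref{little}. We use instead the inequality
\begin{equation}\label{rank}
(\tr F)^2\leq\operatorname{rank}(F)\sum_{i,j}F_{ij}^2,
\end{equation}
valid for every real square matrix $F$. See Alon \cite{alon} for other applications of it.

\begin{lemma}\label{matrices}
Let $r\geq2$, $D\geq1$ and $0 < \eta\leq(2D)^{-8r}$. Let $U_1,\dots,U_m$ be orthogonal $D\times D$ matrices such that $\|(U_i^{-1}U_j)^r-1\|\leq\eta$ and $\|U_i-U_j\|>\eta$ whenever $i\neq j$. Then $m\leq2(D^2+1)^{4rD}$.
\end{lemma}

\begin{proof}
Each eigenvalue of $U_i^{-1}U_j$ is within $\eta$ of an $r$th root of unity. Let $d(i,j)$ be the number of eigenvalues, with multiplicity, for which this root is not $1$. Then $U_i-U_j$ has $d(i,j)$ singular values which are at least $3/r$, and the rest are at most $\eta$. By Weyl's inequality for singular values, $d$ is a metric on $\{1,\dots,m\}$. It takes integer values at most $D$.

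Let $m_k$ be the largest size of a closed ball of radius $k$. Put $E=(D^2+1)^{4r}$ and $Z=\max_{1\leq k\leq D}m_k/E^k$. As $m=m_D$, it suffices to show that $Z\leq2$.

Write $\theta=r\eta$ and
\[
\Pi_{ij}=1-\frac1r\sum_{l=0}^{r-1}(U_i^{-1}U_j)^l.
\]
This matrix has $d(i,j)$ eigenvalues within $\theta$ of $1$, and the others are within $\theta$ of $0$. Moreover $\|1-\Pi_{ij}\|\leq1$, so $|\det(1-\Pi_{ij})|\leq\theta^{d(i,j)}$.

Fix $1\leq k\leq D$ and a ball of radius $k$ and size $m_k$. For $i,j$ in this ball we have $d(i,j)\leq2k$. Truncate the expansion of the determinant in exterior powers, by setting
\[
F_{ij}=\sum_{l=0}^{4k}(-1)^l\tr\textstyle\bigwedge^l\Pi_{ij}.
\]
Each product of eigenvalues that has been omitted contains more than $2k$ of the small ones. The omitted terms therefore contribute at most $3^{2k}\sum_{l>2k}(D\theta)^l\leq(3D\theta)^{2k}$. It follows that
\[
F_{ii}=1\qquad\text{and}\qquad|F_{ij}|\leq2(3D\theta)^{d(i,j)}.
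\]
Our bound on $\eta$ ensures that $9D^2\theta^2E\leq1/9$. So for each $i$,
\[
\sum_jF_{ij}^2\leq1+4\sum_{l=1}^Dm_l(3D\theta)^{2l}\leq1+4Z\sum_{l\geq1}9^{-l}=1+Z/2.
\]
On the other hand, for fixed $i$ the entry $F_{ij}$ is a polynomial of degree at most $4kr$ in the $D^2$ entries of $U_j$. Hence $\operatorname{rank}(F)\leq E^k$. Now \eqref{rank} gives $m_k\leq E^k(1+Z/2)$. This holds for every $k$, so $Z\leq1+Z/2$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alon} N.~Alon, \emph{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. \textbf{18} (2009).

\bibitem{bm} P.~E.~Blanksby and H.~L.~Montgomery, \emph{Algebraic integers near the unit circle}, Acta Arith. \textbf{18} (1971).

\bibitem{bg} E.~Breuillard and B.~Green, \emph{Approximate groups, I: the torsion-free nilpotent case}, arXiv:0906.3598.

\bibitem{bgt} E.~Breuillard, B.~Green and T.~Tao, \emph{The structure of approximate groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 115--221.

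\bibitem{bgt-dim} E.~Breuillard, B.~Green and T.~Tao, \emph{A nilpotent Freiman dimension lemma}, arXiv:1112.4174.

\bibitem{cs} E.~Croot and O.~Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem{em} S.~Eberhard and E.~Maini, \emph{The growth of residually soluble groups}, preprint (2025).

\bibitem{ek} A.~Erschler and A.~Karlsson, \emph{Homomorphisms to $\mathbb R$ constructed from random walks}, Ann. Inst. Fourier \textbf{60} (2010).

\bibitem{ggmt1} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, \emph{On a conjecture of Marton}, Ann. of Math. \textbf{201} (2025).

\bibitem{ggmt2} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{hrushovski} E.~Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. \textbf{25} (2012), 189--243.

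\bibitem{leonard} C.~L\'eonard, \emph{A survey of the Schr\"odinger problem and some of its connections with optimal transport}, Discrete Contin. Dyn. Syst. \textbf{34} (2014).

\bibitem{milnor} J.~Milnor, \emph{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968).

\bibitem{newman} M.~F.~Newman, \emph{The soluble length of soluble linear groups}, Math. Z. \textbf{127} (1972).

\bibitem{ozawa} N.~Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem{pinelis} I.~Pinelis, \emph{Optimum bounds for the distributions of martingales in Banach spaces}, Ann. Probab. \textbf{22} (1994).

\bibitem{raghavan} R.~Raghavan, \emph{Improved bounds for the Freiman-Ruzsa theorem}, arXiv:2512.11217.

\bibitem{robinson} D.~J.~S.~Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

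\bibitem{sanders1} T.~Sanders, \emph{On a nonabelian Balog-Szemer\'edi-type lemma}, J. Aust. Math. Soc. \textbf{89} (2010).

\bibitem{sanders2} T.~Sanders, \emph{On the Bogolyubov-Ruzsa lemma}, Anal. PDE \textbf{5} (2012).

\bibitem{segal} D.~Segal, \emph{Polycyclic groups}, Cambridge University Press, 1983.

\bibitem{tao} T.~Tao, \emph{Product set estimates for non-commutative groups}, Combinatorica \textbf{28} (2008).

\bibitem{tointon1} M.~Tointon, \emph{Freiman's theorem in an arbitrary nilpotent group}, arXiv:1211.3989.

\bibitem{tointon2} M.~Tointon, \emph{Polylogarithmic bounds in the nilpotent Freiman theorem}, arXiv:1812.06735.

\end{thebibliography}

\end{document}
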